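# Exact formulas for the KPZ fixed point on space-time surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bryc and Kuznetsov described the steady state of the KPZ fixed point on an interval before that process had been defined. Aggarwal, Corwin and Schmid recently proposed to study KPZ growth on general space-time surfaces, made of strips and cylinders that split, merge, open and close. They did not expect tractable exact formulas there. We show that such formulas exist.

We consider TASEP on a surface of arbitrary topology, with an arbitrary initial profile. The boundary rates lie in the maximal current region and may change from one stage of the evolution to the next. We express the joint law of the heights through a contour integral of a single Pfaffian. In the KPZ scaling limit this becomes a Fredholm Pfaffian indexed by Bethe roots. This constructs and computes the finite dimensional distributions of the KPZ fixed point on the surface.

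## 1. Notation and background

The KPZ equation on $[0,\ell]$ with Neumann boundary conditions is
$$\partial_tH=\tfrac12\partial_x^2H+\tfrac12(\partial_xH)^2+\text{noise},\qquad \partial_xH(t,0)=u,\quad \partial_xH(t,\ell)=-v .$$
Its steady states were found by Corwin and Knizel [CK]. Bryc and Kuznetsov [BK, Theorem 2.1] gave a Markov description of their large scale limit, which Barraquand and Le Doussal [BLD] had attributed to a KPZ fixed point on an interval. At that time the fixed point had been constructed only on the line [MQR].

Exact formulas are now available on the half-line [Z], where the directed landscape has also been constructed [DZ], and on the circle [P, BL, BLL]. For the totally asymmetric simple exclusion process (TASEP) with two boundaries, decoupled Bethe equations appear in [CN], and their large scale behaviour is studied in [GP].

Aggarwal, Corwin and Schmid [ACS] constructed the periodic directed landscape by gluing. In their Section 1.3 they propose to treat geometries that change with time. In their example a circle splits in two, one of the circles opens into an interval, and the branches then merge. They remark that they "would not expect it to admit analyzable exact formulas". The goal of this paper is to solve such models exactly.

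**Surfaces.** Fix finitely many oriented closed intervals, called *pieces*, and let $\mathsf E$ be the set of their ends. A *gluing* identifies some right ends with left ends, in pairs. It declares every other end to be a *wall*, with a parameter $u>0$. The result is a union of circles and intervals, called its *components*. The glued pairs and the walls are its *joints*.

A *surface* consists of the following data:

- gluings $\mathsf X_1,\dots,\mathsf X_m$ and durations $t_1,\dots,t_m>0$;
- for each $j<m$, a partition of $\mathsf E$ into *junctions*, such that every joint of $\mathsf X_j$ and of $\mathsf X_{j+1}$ lies within one junction.

We write $\mathcal J$ for the collection of the junctions of all these partitions. Here are three examples.

1. One piece that is never glued gives an interval with time-dependent boundary parameters.
2. Two pieces that first form one circle and then two circles, with all four ends in one junction, give a pair of pants.
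3. A junction at which nothing changes serves to observe the height at a space-time point.

**TASEP on a surface.** Replace a piece of length $\ell$ by a path with an even number $n$ of edges, where $n/N\to\ell$. A *profile* on $\mathsf X_j$ is an integer function on the sites, with increments $\pm1$ and even values at the ends of pieces.

Each local maximum $x$ of the profile drops by $2$ at rate $\alpha_x$. Here $\alpha_x=1$, except that at a wall
$$\alpha_x=(1+\bar u)/2,\qquad \bar u=u/\sqrt N\in(0,1).$$
On an interval this is the height function of open TASEP.

We start from a profile $f_N$ on $\mathsf X_1$. Stage $j$ lasts for time $\tau_j=t_jN^{3/2}$, after which we add $2k_j$ to the profile, where $k_j=\lfloor\tau_j/4\rfloor$.

If $j<m$, we then record $H_J=\max_{e\in J}h(e)$ for each junction $J$. The next stage starts from the least profile on $\mathsf X_{j+1}$ that is at least $h$ on each piece and at least $H_J$ on each $J$. As in last passage percolation, ends that meet take the maximum of their heights. We write $\mathsf h$ for the profile after stage $m$.

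We compute the law of $(H,\mathsf h)$ through a modified process. Given even levels $b_J\le a_J$, use $a_J$ in place of $H_J$ when starting the next stage. For this modified process and a profile $g_N$ on $\mathsf X_m$, let
$$\Phi_N(a,b,g_N)=\mathbb P\big(H_J\le b_J\text{ for all }J\in\mathcal J,\ \mathsf h\le g_N\big).$$
The two processes coincide on the event $\{H=a\}$. Hence, for the original process,
$$\mathbb P(H=r,\ \mathsf h\le g_N)=\Big(\prod_{J}\nabla_J^{2}\Big)\Phi_N(r,r,g_N),\tag{1.1}$$
where $\nabla_J^\delta$ is the backward difference with step $\delta$ in the variable $b_J$.

**Earlier ideas used here.** An integral over one auxiliary variable per time, with a sum over Bethe roots inside, is the form of the periodic formulas of [P, BL]. Our $\mathcal E$ and $\chi$ are analogues of the energy and characteristic functions of [BLL]. Encoding a profile by a killed random walk comes from [MQR], and checking the Kolmogorov equation by finite rank perturbations comes from [NQR].

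Our wall weights are those of the steady states in [BK, BCY, BZ]. For an interval, our root equation is that of [CN]. Lemma 3.5 is a relative of the Borodin–Okounkov identity [BO]. The main new step is Proposition 3.7, which passes from one geometry to another.

**Notation.** Components are denoted by $\mathfrak c$, and $C,c$ are positive constants. For antisymmetric matrices $A,B$ we write
$$\operatorname{Pf}(I-AB)=\sum_{S}\operatorname{Pf}A_S\,\operatorname{Pf}B_S ,\tag{1.2}$$
where $S$ runs over finite index sets of even size. For finite matrices the square of (1.2) is $\det(I-AB)$; see [S]. We also use that a Pfaffian is affine along any antisymmetric perturbation of rank two.

## 2. Main results

### 2.1. Ingredients of the formula

The data are real levels $b_J\le a_J$, a function $f$ on $\mathsf X_1$ and a function $g$ on $\mathsf X_m$. We assume that $f$ and $-g$ are upper semicontinuous, take values in $[-\infty,\infty)$, and are not identically $-\infty$ on any component.

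To each joint $p$ of each $\mathsf X_j$ we attach a variable $z_p$ with $0<|z_p|<1/2$. We put $z_{\mathfrak c}=\prod_{p\in\mathfrak c}z_p$.

**Operators.** We work on $L^2(\mathbb R)^{\mathsf E}$ with the bilinear product $\langle\varphi,\varphi'\rangle=\sum_e\int\varphi_e\varphi'_e$. Let $\varepsilon$ be multiplication by $+1$ at left ends and by $-1$ at right ends.

If $e,\bar e$ are the ends of a piece of length $\ell$, set
$$(\mathsf T\varphi)_e(r)=\mathbb E\,\varphi_{\bar e}(r+B_\ell),$$
where $B$ is a standard Brownian motion, viewed as running from $e$ to $\bar e$. The operator $\mathsf T_f$ keeps only the paths that stay strictly above $f$. The operator $\mathsf T^g$ keeps only those that stay weakly below $g$.

The gluing $\mathsf X_j$ defines an operator $\mathsf C_j$ by
$$(\mathsf C_j\varphi)_e=\begin{cases}z_p\,\varphi_{e'}&\text{if }p=\{e,e'\}\text{ is a glued pair},\\ z_p^2\,A_u*\varphi_e&\text{if }p=\{e\}\text{ is a wall},\end{cases}\qquad A_u(r)=\tfrac u2\operatorname{sgn}(r)e^{-u|r|}.$$
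Let $\mathsf K_j=\mathsf T\mathsf C_j$ and $\mathsf K_0=\mathsf K_{m+1}=0$.

To the initial profile, the changes of gluing and the final profile we assign *scatterers*
$$(\tilde{\mathsf T}_j,\tilde{\mathsf C}_j)=\begin{cases}(\mathsf T_f,\ \mathsf C_1),&j=0,\\ (\mathsf T,\ \mathbf 1_{\le b}\mathsf C_j\mathbf 1_{\le b}+\mathbf 1_{>a}\mathsf C_{j+1}\mathbf 1_{>a}),&0<j<m,\\ (\mathsf T^g,\ \mathsf C_m),&j=m.\end{cases}\tag{2.1}$$
At each end we use the levels of its junction. Thus a path sees the old geometry below $b$ and the new one above $a$.

Put $\tilde{\mathsf K}_j=\tilde{\mathsf T}_j\tilde{\mathsf C}_j$. The operators $\varepsilon\tilde{\mathsf T}_j$ and $\varepsilon\tilde{\mathsf C}_j$ are antisymmetric, and $\|\tilde{\mathsf K}_j\|<1/2$. The *energy* of a scatterer is defined by
$$\log\mathcal E_j=-\sum_{n\ge1}\frac1{2n}\sum_{e}\int_{\mathbb R}\big[\tilde{\mathsf K}_j^n-\mathbf 1_{r<0}\mathsf K_j^n-\mathbf 1_{r>0}\mathsf K_{j+1}^n\big](e,r;e,r)\,dr,\tag{2.2}$$
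where a diagonal value means the total weight of closed paths.

**Modes.** On the exponential $e^{-yr}$, the heat kernel acts by $e^{\ell y^2/2}$. The kernel $A_u$ acts, by analytic continuation, by $\hat A_u(y)=uy/(u^2-y^2)$. This gives matrices $\hat{\mathsf C}_j(y)$ and $\hat{\mathsf K}_j(y)$.

We have $\Delta_j:=\det(I-\hat{\mathsf K}_j)=\prod_{\mathfrak c}\Delta_{\mathfrak c}$, where for a component of length $\ell$
$$\begin{aligned}\Delta_{\mathfrak c}&=1-z_{\mathfrak c}^2\kappa_{\mathfrak c},&\kappa_{\mathfrak c}(y)&=\hat A_u(y)\hat A_v(y)e^{\ell y^2}&&\text{(interval with walls }u,v),\\ \Delta_{\mathfrak c}&=(1-z_{\mathfrak c}\kappa_{\mathfrak c})^2,&\kappa_{\mathfrak c}(y)&=e^{\ell y^2/2}&&\text{(circle)}.\end{aligned}$$
Its zeros are the *roots*. They come in pairs $\pm y$, and none is purely imaginary.

For an interval, a multiple root solves a cubic equation in $y^2$ that does not involve $z$. Excluding finitely many values of $|z_{\mathfrak c}|$ therefore makes these roots simple. We fix a torus $\Gamma=\{|z_p|=\varrho_p\}$ on which this is so.

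A *mode* of $\mathsf X_j$ is a function $\Xi=e^{-yr}\mathbf m$ with $\hat{\mathsf K}_j(y)\mathbf m=\mathbf m$. A root of an interval carries one mode. A root of a circle carries two, one for each direction. Let $\mathcal V_j^\pm$ be the span of the modes with $\pm\operatorname{Re}y>0$, and let $\mathcal V_j=\mathcal V_j^+\oplus\mathcal V_j^-$.

For modes of the same stage with opposite roots, put
$$\omega(e^{-yr}\mathbf m,\ e^{yr}\mathbf m')=\big(\varepsilon\hat{\mathsf C}_j(-y)\mathbf m'\big)\cdot\hat{\mathsf K}_j'(y)\mathbf m ,\tag{2.3}$$
and put $\omega=0$ for all other pairs of modes.

Since $\hat{\mathsf K}_j$ is a union of weighted cycles, (2.3) is a logarithmic derivative.

- On an interval, normalize $\mathbf m$ and $\mathbf m'$ to equal $1$ at the left wall $p$. Then (2.3) equals $-z_p^2\hat A_u(y)(\log\kappa_{\mathfrak c})'(y)$.
- On a circle, $\omega$ pairs modes of opposite directions. It equals $\pm(\log\kappa_{\mathfrak c})'(y)$ when the rightward mode, and $\mathsf C_j$ applied to the leftward mode, have coefficient $1$ at a fixed left end.

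We use these modes as a basis. The form $\omega$ is symmetric and nondegenerate. Define the antisymmetric form $\Omega(\Xi,\cdot)=\pm\omega(\Xi,\cdot)$ for $\Xi\in\mathcal V_j^\pm$.

**Scattering forms.** Let $\vartheta$ be a smooth step function that varies only in a bounded window. The *truncation* $\varphi$ of a mode $\Xi$ is
$$\varphi_e=\vartheta\,\Xi_e\ \text{ at a glued end},\qquad \varphi_e=\frac{(u^2-\partial_r^2)(\vartheta\,\Xi_e)}{u^2-y^2}\ \text{ at a wall}.$$
At a wall, $A_u*\varphi_e=-u\,\partial_r(\vartheta\Xi_e)/(u^2-y^2)$. So both $\varphi$ and $\mathsf C_j\varphi$ vanish on one side of the window, and agree with $\Xi$ and $\mathsf C_j\Xi$ on the other.

The modes *incident* on scatterer $j$ are of two kinds:

- those of $\mathcal V_j^+$, kept below a window that lies under all the levels $b$ (or under $g$);
- those of $\mathcal V_{j+1}^-$, kept above a window that lies over all the levels $a$ (or over $f$).

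For two incident modes put $\sigma=\varphi-\tilde{\mathsf K}_j\varphi$, define $\sigma'$ likewise, and set
$$\chi_j(\Xi,\Xi')=\langle\tilde{\mathsf C}_j\varphi,\varepsilon\sigma'\rangle+\langle\sigma,\varepsilon\tilde{\mathsf C}_j(I-\tilde{\mathsf K}_j)^{-1}\sigma'\rangle.\tag{2.4}$$
The functions $\sigma$ have Gaussian tails, so (2.4) converges. We shall see that it is antisymmetric and independent of the truncations. Every basis mode is incident on exactly one scatterer, so $\chi=\bigoplus_j\chi_j$ is a form on $\bigoplus_j\mathcal V_j$.

### 2.2. Limit theorems

We write $f_N\to f$ if $\max_I(N^{-1/2}f_N-\varpi)\to\max_I(f-\varpi)$ for every piece $I$ and every continuous $\varpi$. Here lattice pieces are rescaled linearly. This allows narrow wedges.

**Theorem 2.1.** *Suppose that $f_N\to f$, $-g_N\to-g$, and $N^{-1/2}(a^N,b^N)\to(a,b)$ with $b^N\le a^N$. Then $\Phi_N(a^N,b^N,g_N)$ converges to*
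$$\Phi(a,b,g)=\oint_\Gamma\ \prod_{j=0}^m\mathcal E_j\ \prod_{j=1}^m\exp\Big(\frac{t_j}{8\pi}\int_{\mathbb R}s^2\log\Delta_j(\mathrm is)\,ds\Big)\ \operatorname{Pf}\big(I-\mathsf U\Omega^{-1}\chi\big)\prod_p\frac{dz_p}{2\pi\mathrm iz_p}.\tag{2.5}$$
*Here $\mathsf U$ multiplies the modes of $\mathsf X_j$ with roots $\pm y$, $\operatorname{Re}y>0$, by $e^{t_jy^3/6}$. The series (1.2) for the Pfaffian converges absolutely and uniformly on $\Gamma$.*

The proof is in Section 4.1. The next result is the limit of (1.1).

**Theorem 2.2.** *Suppose that $f_N\to f$ and that $N^{-1/2}f_N$ is uniformly bounded. Choose points $x_1,\dots,x_q\in\mathsf X_m$, at least one in each component. For the original process,*
$$N^{-1/2}\big((H_J)_{J\in\mathcal J},\,\mathsf h(x_1),\dots,\mathsf h(x_q)\big)$$
*converges in law to a finite random vector. At each continuity point $(\bar r,s)$, the limiting distribution function equals*
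$$\lim_{\delta\downarrow0}\ \sum_{r\in(\delta\mathbb Z)^{\mathcal J},\ r\le\bar r}\Big(\prod_J\nabla_J^\delta\Big)\Phi(r,r,g),\tag{2.6}$$
*where $g(x_i)=s_i$ and $g=+\infty$ elsewhere.*

Here $x_i$ is replaced on the lattice by a nearest site. The proof is in Section 4.2. By example 3, the theorem covers the joint law at any finite set of space-time points. We call the limit the *KPZ fixed point on the surface*.

**Remark.** We treat walls with $0<u<\infty$ that do not move during a stage. We prove convergence of finite dimensional distributions only, and we do not construct the directed metric proposed in [ACS].

### 2.3. The formula for finite $N$

All the ingredients have lattice versions. Heights at ends lie in $2\mathbb Z$, and integrals become sums. In (2.2), the point $r=0$ receives half of each indicator. Brownian motion becomes simple random walk, and $A_u$ becomes
$$\frac{\bar u}{1-\bar u^2}\operatorname{sgn}(r)\,\theta^{|r|/2},\qquad\theta=\frac{1-\bar u}{1+\bar u}.$$
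This kernel has $\ell^1$ norm at most $1$.

The exponential $e^{-yr}$ becomes $\zeta^{r/2}$, where $\zeta=\zeta(w)=(1-w)/(1+w)$. A piece with $n$ edges acts on it by $(1-w^2)^{-n/2}$, and the wall kernel acts by $\bar uw/(\bar u^2-w^2)$.

In (2.3), $\partial_y$ becomes $-\zeta\partial_\zeta=\frac12(1-w^2)\partial_w$. In a truncation, $u^2-\partial_r^2$ and $-u\partial_r$ become the three-term difference operators with symbols $(\bar u^2-w^2)/(1-w^2)$ and $\bar uw/(1-w^2)$.

There are finitely many roots. Put
$$\lambda_j=\frac1{8\pi}\int_{\mathbb R}\log\Delta_j(\mathrm is)\,ds,\qquad\log\mu_{\mathfrak c}=\frac1{2\pi}\int_{\mathbb R}\frac{\log\Delta_{\mathfrak c}(\mathrm is)}{1+s^2}\,ds,\qquad\mu_j=\prod_{\mathfrak c\subset\mathsf X_j}\mu_{\mathfrak c}.$$

**Theorem 2.3.** *If the lattice roots of each interval are simple on $\Gamma$, then*
$$\Phi_N(a,b,g_N)=\oint_\Gamma\ \prod_{j=0}^m\mathcal E_j\ \prod_{j=1}^me^{\tau_j\lambda_j}\mu_j^{-k_j}\ \operatorname{Pf}\big(I-\mathsf U\Omega^{-1}\chi\big)\prod_p\frac{dz_p}{2\pi\mathrm iz_p},\tag{2.7}$$
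*where $\mathsf U$ multiplies the modes of $\mathsf X_j$ with roots $\pm w$, $\operatorname{Re}w>0$, by $e^{-\tau_jw/2}\zeta(w)^{-k_j}$.*

## 3. Proof of Theorem 2.3

We fix $N$ and a stage $j$, and often omit the index $j$.

### 3.1. Paths and modes

Consider the directed graph whose vertices are triples (site, height, direction), where the site and the height have equal parity. From a vertex there are two steps of weight $1/2$ to the next site in its direction, changing the height by $\pm1$. A vertex arriving at the end of a piece is instead joined to vertices leaving an end, with the weights given by $\mathsf C$. At a glued joint we merge the two vertices so joined, and let $z_p$ multiply the next step.

Let $W$ be the weight matrix. Each scatterer similarly gives a graph $\tilde W$, from which the vertices forbidden by $f$ or $g$ are deleted. Solutions of $\varphi=\mathsf K\varphi$ correspond to solutions of $\varphi=W\varphi$, and we identify them. A sum of an exponential over wall jumps is a geometric series, and we always evaluate it in closed form.

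We use three facts about these graphs.

- The operator $I-W$ is invertible on $\ell^2$, since $\|\mathsf C\|<1/2$. The same holds for $\tilde W$, and after deleting any vertices.
- A path changes direction exactly at wall jumps. Reversing the path changes the sign of each such jump and of nothing else.
- The quantity $-2\log\mathcal E$ is the total mass of the loop measure [LL, Chapter 9], less the two subtracted terms in (2.2). These sums converge absolutely by (4.3) below.

Let $h$ be a profile. Let $F$ be the set of vertices at heights $\le h$, and let $D$ be its complement. We introduce linear functionals $\Lambda_i$, one for each edge and one for each wall.

- For an edge, $\Lambda_i(\varphi)$ is the value of $\varphi$ at the upper endpoint of this edge of $h$, in the direction that arrives along the edge.
- For a wall $e$, $\Lambda_i(\varphi)=\sum_{k\ge0}\theta^k\varphi_e(h(e)-2k)$, evaluated at the vertices leaving the wall.

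These account for all transitions from $D$ to $F$. That is,
$$\mathbf 1_DW\mathbf 1_F\varphi=\sum_i\Lambda_i(\varphi)\,\mathbf s_i\tag{3.1}$$
for fixed vectors $\mathbf s_i\in\ell^2(D)$. Write $W_D=\mathbf 1_DW\mathbf 1_D$.

**Lemma 3.1.** *The $\Lambda_i$ form a basis of the dual of $\mathcal V^+$. If $\varphi\in\ell^2(D)$ and $(I-W_D)\varphi$ is a combination of the $\mathbf s_i$, then $\varphi$ is the restriction of an element of $\mathcal V^+$. The same holds with up and down exchanged.*

*Proof.* For a component with $n$ edges, the numerator of $\Delta_{\mathfrak c}$ is an even polynomial. Its degree is $2n+4$ for an interval and $2n$ for a circle, and it has no imaginary zeros. So $\dim\mathcal V^+$ equals the number of functionals.

For $\Xi\in\mathcal V^+$ we have $\Xi|_D\in\ell^2$, and (3.1) gives $(I-W_D)\Xi|_D=\sum_i\Lambda_i(\Xi)\mathbf s_i$. Since $I-W_D$ is invertible, the $\Lambda_i$ have no common zero in $\mathcal V^+$ other than $0$. Both claims follow. Reflecting the heights only changes the sign of the wall kernels. ∎

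Let $\Xi^{(i)}\in\mathcal V^+$ be the dual basis. Put $\Pi_h=\sum_i\Xi^{(i)}\Lambda_i$, which projects $\mathcal V$ onto $\mathcal V^+$.

**Lemma 3.2.** *The form $\chi_j$ is antisymmetric. For an incident mode $\Xi$ with truncation $\varphi$, there is a unique solution of $\psi=\tilde W\psi$ with $\psi-\varphi\in\ell^2$. Far below, $\psi-\varphi$ agrees with an element of $\mathcal V_j^-$, and far above with an element of $\mathcal V_{j+1}^+$. The sum of these two elements is $\mathsf S_j\Xi$, where $\mathsf S_j=\Omega^{-1}\chi_j$. In particular, $\chi_j$ does not depend on the truncations.*

*Proof.* The solution is $\psi=\varphi-(I-\tilde{\mathsf K})^{-1}\sigma$. Since $\sigma$ has finite support, Lemma 3.1 gives its form far above and far below.

For functions that agree with combinations of modes far above and far below, put
$$\mathcal B(\varphi,\varphi')=\langle\tilde{\mathsf C}\varphi,\varepsilon(I-\tilde{\mathsf K})\varphi'\rangle+\langle(I-\tilde{\mathsf K})\varphi,\varepsilon\tilde{\mathsf C}\varphi'\rangle .$$
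We claim Green's formula
$$\mathcal B(\varphi,\varphi')=\omega(\varphi_{+\infty},\varphi'_{+\infty})-\omega(\varphi_{-\infty},\varphi'_{-\infty}).\tag{3.2}$$

By antisymmetry of $\varepsilon\tilde{\mathsf T}$ and $\varepsilon\tilde{\mathsf C}$, the form $\mathcal B$ vanishes on $\ell^2$. Both sums in $\mathcal B$ are finite. Subtracting truncations with distant windows therefore reduces (3.2) to one case: the geometry is free, $\varphi$ is the upper truncation of $\zeta_0^{r/2}\mathbf m$, and $\varphi'$ is a mode. Lower truncations give the opposite sign.

The transform $\hat\varphi(\zeta)=\sum_r\zeta^{-r/2}\varphi(r)$ equals $\mathbf m/(1-\zeta_0/\zeta)$ plus a Laurent polynomial. If $\varphi'=\zeta^{-r/2}\mathbf m'$, then $\mathcal B$ is the product of $(I-\hat{\mathsf K}(\zeta))\hat\varphi(\zeta)$ with $\varepsilon\hat{\mathsf C}(1/\zeta)\mathbf m'$. The latter is a left null vector of $I-\hat{\mathsf K}(\zeta)$. The product is thus zero when $\zeta\ne\zeta_0$, and the pole gives (2.3) when $\zeta=\zeta_0$. This proves (3.2).

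Now $\chi_j(\Xi,\Xi')=\mathcal B(\varphi,\varphi'-\psi')$, so (3.2) gives $\chi_j=\Omega\mathsf S_j$. The second term of (2.4) is antisymmetric. The symmetrization of the first term is $\mathcal B(\varphi,\varphi')$, which vanishes by (3.2). ∎

We write $\mathcal E_h,\chi_h,\mathsf S_h$ for the data of the scatterer $(\mathsf T_h,\mathsf C)$. For $\Xi\in\mathcal V^-$, the restriction of $\Xi-\Pi_h\Xi$ to $D$ solves $\psi=W_D\psi$. Hence
$$\mathsf S_h=-\Pi_h|_{\mathcal V^-}.\tag{3.3}$$

### 3.2. Eigenfunctions

We say that $h$ *passes* if $h\le b$ at all ends (when $j<m$), or if $h\le g_N$ (when $j=m$). In this case the graph $\tilde W$ of scatterer $j$ agrees with $W$ on $F$, and (3.1) holds for it with other vectors $\mathbf s_i$. Deleting $F$ from $\tilde W$ gives a new scatterer, with data $\mathcal E_{h,j},\chi_{h,j},\mathsf S_{h,j}$.

Let $Y$ be the operator on $\mathcal V$ that multiplies each mode by its root $w$. Let $x$ be a local maximum of $h$, and let $h^x$ be the profile after it drops. Let $\xi^\pm$ be the two vertices at $(x,h(x))$. Exactly two functionals, $\Lambda^\pm$, involve these vertices. Put
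$$d^\pm(\varphi)=\Lambda^\pm(\varphi)-\varphi(\xi^\pm)+\sum_{\eta\in F}W(\xi^\pm,\eta)\varphi(\eta).$$
Let $\rho_x$ be the total $W$-weight of the paths from $\xi^+$ to $\xi^+$ whose intermediate vertices lie in $D$. If $h$ passes, let $\tilde\rho_x$ be the same quantity for $\tilde W$.

**Lemma 3.3.**

1. *If $\Lambda_i$ belongs to no local maximum, then on $\mathcal V$ we have $\Lambda_iY=c_i\Lambda_i+(\text{a multiple of another }\Lambda_k)$. Here $c_i=1$ for an edge and $c_i=\bar u$ for a wall.*
2. *On $\mathcal V$, the pair $2\alpha_xd^\pm-\Lambda^\pm Y$ is obtained from the pair $\Lambda^\pm$ by a $2\times2$ matrix of trace $2\alpha_x$. The functionals of $h^x$ span the same space as $d^\pm$ and the $\Lambda_i$ other than $\Lambda^\pm$.*
3. *We have $\mathcal E_{h^x}=(1-\rho_x)\mathcal E_h$. Suppose that $\psi=W\psi$, that $\psi|_D\in\ell^2$, and that all $\Lambda_i(\psi)$ other than $\Lambda^\pm(\psi)$ vanish. Then $d^\pm(\psi)=(1-\rho_x)\Lambda^\pm(\psi)$. If $h$ passes, the same holds with $\tilde W$, $\tilde\rho_x$ and $\mathcal E_{h,j}$.*

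*Proof.* Let $\xi_\uparrow,\xi_\downarrow$ be the successors of a vertex $\xi$, and let $\gamma/2$ be the weight of these steps. A mode satisfies $\Xi(\xi_\uparrow)=\zeta\,\Xi(\xi_\downarrow)$, so
$$(1-w)\Xi(\xi)=\gamma\,\Xi(\xi_\uparrow),\qquad(1+w)\Xi(\xi)=\gamma\,\Xi(\xi_\downarrow).$$
The first identity gives part 1 for edges. At a maximum that is not a wall, the second gives $2d^\pm=\Lambda^\pm(1+Y)$. These are multiples of the two new functionals of $h^x$.

At a wall, write $\alpha=(1+\bar u)/2$ and $\beta=z_p^2\bar u$. Let $\phi$ be the value of a mode at the vertex leaving the wall at height $h$. The wall functional equals
$$\Lambda^+=\frac{\alpha(1-w)}{\bar u-w}\,\phi .$$
If the wall is not a maximum, then $\Lambda^+(\bar u-Y)$ is $\alpha$ times the functional of the first edge. This completes part 1.

If the wall is a maximum, then
$$\Lambda^-=\frac{\beta w}{\bar u^2-w^2}\,\phi,\qquad d^+=\frac{1-w^2}{2(\bar u-w)}\,\phi,\qquad d^-=\frac{\beta(1+w)}{4\alpha(\bar u-w)}\,\phi .$$
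Therefore
$$2\alpha d^+=\Lambda^+(Y+1),\qquad2\alpha d^-=\Lambda^-(Y+\bar u)+\frac\beta{2\alpha}\Lambda^+,$$
and the trace is $1+\bar u=2\alpha$. The new functionals are $\alpha(1+w)\phi/(\bar u-w)$ and $(1+w)\phi$, which have the same span as $d^\pm$. This proves part 2.

For part 3, consider the $2\times2$ matrix of excursions through $D$ between the vertices $\xi^\pm$. Reversal shows that its diagonal entries agree. A path from $\xi^\pm$ to $\xi^\mp$ has an odd number of wall jumps, so reversal also shows that the off-diagonal entries vanish. The matrix is thus $\rho_xI$. The loops added when $x$ drops have mass $-\log\det(I-\rho_xI)$, which gives the ratio of energies.

Finally, by (3.1), $\psi|_D$ is the harmonic extension of the values $\Lambda^\pm(\psi)$ placed at $\xi^\pm$. Hence
$$d^\pm(\psi)=\Lambda^\pm(\psi)-\sum_{\eta\in D}W(\xi^\pm,\eta)\psi(\eta)=(1-\rho_x)\Lambda^\pm(\psi).$$
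The argument for $\tilde W$ is the same. ∎

Write $\Xi^{(\pm)}$ for the dual vectors of $\Lambda^\pm$. Parts 2 and 3 give
$$\Pi_{h^x}-\Pi_h=\frac1{1-\rho_x}\sum_\pm\Xi^{(\pm)}\,d^\pm(I-\Pi_h).\tag{3.4}$$
Indeed, subtracting the right side from $I-\Pi_h$ produces vectors annihilated by all the functionals of $h^x$.

For an even set $S$ of basis modes of $\mathcal V^-$, with roots $-w$, define
$$\Psi_h(S)=\mathcal E_h\operatorname{Pf}(\chi_h)_S .$$

**Proposition 3.4.** *We have*
$$\sum_x\alpha_x\big(\Psi_{h^x}(S)-\Psi_h(S)\big)=\Big(\lambda-\frac12\sum_Sw\Big)\Psi_h(S).\tag{3.5}$$
*Lowering $h$ by $2$ on a component $\mathfrak c$ multiplies $\Psi_h(S)$ by $\mu_{\mathfrak c}\prod_{S\cap\mathfrak c}\zeta(w)$. Moreover, $\mu_{\mathfrak c}=C_{\mathfrak c}\prod(1+w)$, where the product runs over the basis modes of $\mathfrak c$ in $\mathcal V^+$ and $C_{\mathfrak c}>0$ does not depend on $z$.*

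*Proof.* For $G(w)=w$ or $G(w)=\log(1+w)$, the argument principle in the right half-plane gives
$$\sum_{\text{zeros of }\Delta_{\mathfrak c}}G-\sum_{\text{poles of }\Delta_{\mathfrak c}}G=\frac1{2\pi}\int_{\mathbb R}G'(\mathrm is)\log\Delta_{\mathfrak c}(\mathrm is)\,ds.\tag{3.6}$$
There is a pole at $1$ for each edge and a pole at $\bar u$ for each wall. The second choice of $G$ gives the product formula for $\mu_{\mathfrak c}$.

By (2.2), lowering $h$ on $\mathfrak c$ adds $\frac12\oint\log\Delta_{\mathfrak c}\,\frac{d\zeta}{2\pi\mathrm i\zeta}=\log\mu_{\mathfrak c}$ to $\log\mathcal E_h$. By translation, it multiplies each index of $\chi_h$ in $\mathfrak c$ by $\zeta(w)$.

Next we compute the trace of $Y$ on $\mathcal V^+$ as $\sum_i\Lambda_i(Y\Xi^{(i)})$. By Lemma 3.3, a functional that belongs to no maximum contributes $c_i$. A maximum contributes $4\alpha_x(1-\rho_x)-2\alpha_x$, and $2\alpha_x$ is the sum of its two constants $c_i$. So (3.6) with $G(w)=w$ gives
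$$-\sum_x\alpha_x\rho_x=\lambda.\tag{3.7}$$

Parts 1 and 2 of Lemma 3.3 and (3.4) also give
$$\sum_x2\alpha_x(1-\rho_x)(\Pi_{h^x}-\Pi_h)=\Pi_hY(I-\Pi_h)=\Pi_hY-Y\Pi_h .$$
By (3.3), this says that for modes with roots $-w$ and $-w'$,
$$\sum_x\alpha_x(1-\rho_x)(\chi_{h^x}-\chi_h)=-\tfrac12(w+w')\chi_h .$$
Each $\chi_{h^x}-\chi_h$ has rank at most two, so it changes the Pfaffian linearly. Therefore
$$\sum_x\alpha_x(1-\rho_x)\big(\operatorname{Pf}(\chi_{h^x})_S-\operatorname{Pf}(\chi_h)_S\big)=-\frac12\sum_Sw\ \operatorname{Pf}(\chi_h)_S .$$
Together with (3.7), this is (3.5). ∎

### 3.3. Changing the geometry

Write
$$\mathsf S_j=\begin{pmatrix}M_{11}&M_{12}\\M_{21}&M_{22}\end{pmatrix}:\ \mathcal V_j^+\oplus\mathcal V_{j+1}^-\to\mathcal V_j^-\oplus\mathcal V_{j+1}^+ .$$
The operator $\mathsf S_hM_{11}$ is a product of two antisymmetric matrices.

**Lemma 3.5.** *If $h$ passes, then $I-\mathsf S_hM_{11}$ is invertible and*
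$$\mathcal E_{h,j}=\mathcal E_h\,\mathcal E_j\operatorname{Pf}(I-\mathsf S_hM_{11}),\qquad\mathsf S_{h,j}=M_{22}+M_{21}(I-\mathsf S_hM_{11})^{-1}\mathsf S_hM_{12}.$$

*Proof.* Let $\psi$ be the solution from Lemma 3.2 with incident modes $\Xi\in\mathcal V_j^+$ and $\Xi'\in\mathcal V_{j+1}^-$. The graphs $W$ and $\tilde W$ agree on $F$. For each wall, the jumps out of $F$ have the same exponential dependence on the starting height in both graphs. So the reflected Lemma 3.1 applies to $(\psi-\Xi)|_F$, and
$$\psi=\Xi+M_{11}\Xi+M_{12}\Xi'\quad\text{on all of }F.\tag{3.8}$$
The functionals $\Lambda_i$ and $d^\pm$ depend only on values on $F$. They may therefore be computed from (3.8).

Take $\Xi'=0$. By (3.3), $\Pi_h(I+M_{11})=I-\mathsf S_hM_{11}$ on $\mathcal V^+$. Suppose that this operator is invertible for $h^x$. If $\Xi$ lies in its kernel for $h$, then all $\Lambda_i(\psi)$ vanish, and so $d^\pm(\psi)=0$ by Lemma 3.3. Then $\Xi$ lies in the kernel for $h^x$, and $\Xi=0$. So the operator is invertible for $h$ as well.

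Choose $\Theta^\pm\in(I+M_{11})\mathcal V^+$ with $\Pi_h\Theta^\pm=\Xi^{(\pm)}$. By (3.4) and part 3 of Lemma 3.3, applied to both graphs,
$$(\Pi_{h^x}-\Pi_h)\Theta^\pm=\nu\,\Xi^{(\pm)},\qquad\nu=\frac{\rho_x-\tilde\rho_x}{1-\rho_x}.$$
The range of $\Pi_{h^x}-\Pi_h$ lies in the span of $\Xi^{(\pm)}$. Hence replacing $\mathsf S_h$ by $\mathsf S_h+s(\mathsf S_{h^x}-\mathsf S_h)$ multiplies $\det(I-\mathsf S_hM_{11})$ by $(1+s\nu)^2$.

The Pfaffian is a polynomial in $s$, so it is multiplied by $1+s\nu$. At $s=1$ this factor is $(1-\tilde\rho_x)/(1-\rho_x)$. Consequently the ratio
$$\mathcal E_h\,\mathcal E_j\operatorname{Pf}(I-\mathsf S_hM_{11})/\mathcal E_{h,j}$$
takes the same value at $h$ and at $h^x$.

The profile $h-2k$ is reached from $h$ by finitely many drops. As $k\to\infty$ we have $\mathsf S_{h-2k}\to0$. Also $\mathcal E_{h-2k,j}/(\mathcal E_{h-2k}\mathcal E_j)\to1$. Indeed, the subtracted terms in (2.2) cancel, and what remains involves only loops that reach from $h-2k$ up to the place where $\tilde W$ differs from $W$. This proves invertibility and the first formula.

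For the second formula, choose $\Xi=(I-\mathsf S_hM_{11})^{-1}\mathsf S_hM_{12}\Xi'$. Then all the $\Lambda_i$ annihilate (3.8). So $\psi|_D$ is the solution of Lemma 3.2 for the scatterer with $F$ deleted. ∎

For a joint $p$ of $\mathsf X_j$, put $d_p(h)=(b_p-h(p))/2$ if $j<m$, where $b_p$ is the level of its junction. If $j=m$, let $d_p(h)$ be the minimum of $(g_N-h)/2$ over the component of $p$. Thus $h$ passes if and only if all $d_p(h)\ge0$.

For $j<m$, let $h^+$ be the least profile on $\mathsf X_{j+1}$ that is at least $h$ on the pieces and at least $a$ at the ends.

**Lemma 3.6.** *Suppose that $h$ passes. Then $\mathcal E_{h,j}\operatorname{Pf}(\chi_{h,j})_S$ is a polynomial in the variables $z_p$ of $\mathsf X_j$, of degree at most $d_p(h)$ in $z_p$. Its constant term is $\Psi_{h^+}(S)$ if $j<m$. If $j=m$, then $S$ is empty and the constant term is $1$.*

*Proof.* Let $j<m$. The variable $z_p$ enters only through $\mathsf C_j$ restricted to the $d_p$ heights in $(h(p),b_p]$. After multiplication by $\varepsilon$, this is a sum of antisymmetric operators of rank two. For a glued pair there are $d_p$ of them, with coefficient $z_p$. For a wall there are at most $d_p/2$, with coefficient $z_p^2$.

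Adding $s$ times one such operator multiplies $\det(I-\tilde{\mathsf K})$ by a factor $(1-s\rho)^2$, by antisymmetry. So it multiplies $\mathcal E$ by $1-s\rho$. By the resolvent identity, it adds to $\chi$ a form of rank at most two, with coefficient $s/(1-s\rho)$. Hence $\mathcal E\operatorname{Pf}\chi_S$ is affine in each coefficient. This gives the degree bounds, first for small $z$ and then by analyticity.

When all these $z_p$ vanish, paths move in the geometry $\mathsf X_{j+1}$, above $h$ and above the levels $a$. Such paths have steps $\pm1$. A closed path, or a path that begins and ends very high, therefore satisfies these constraints exactly when it stays above $h^+$. Taking very high windows in (2.4), we obtain $\mathcal E_{h^+}$ and $\chi_{h^+}$.

If $j=m$, the graph is finite. Then $\mathcal E_{h,m}^2=\det(I-\tilde W)$ is the square of a Pfaffian, so $\mathcal E_{h,m}$ is a polynomial. Expand the determinant over families of disjoint loops. Each passage through a fixed site of $\mathfrak c$ accounts for one factor $z_{\mathfrak c}$, and some site carries only $2d_p$ vertices. So the determinant has degree at most $2d_p$ in $z_p$. ∎

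For any profile $h$ on $\mathsf X_j$, define
$$X(h)=\mathcal E_h\,\mathcal E_j\operatorname{Pf}(I-\mathsf U\Omega^{-1}\chi),$$
where the Pfaffian is formed on $\mathcal V_j\oplus\dots\oplus\mathcal V_m$ from $\chi_h,\chi_j,\dots,\chi_m$, with $\mathsf U$ replaced by $I$ on $\mathcal V_j$.

Let $X^+(h^+)$ be $\mathcal E_{h^+}$ times the Pfaffian formed on $\mathcal V_{j+1}\oplus\dots\oplus\mathcal V_m$ from $\chi_{h^+},\chi_{j+1},\dots,\chi_m$. For $j=m$, put $X^+=1$.

**Proposition 3.7.** *For every $h$, the function $X(h)$ is a Laurent polynomial in the variables $z_p$ of $\mathsf X_j$. Its constant term is $X^+(h^+)$ if $h$ passes, and $0$ otherwise.*

*Proof.* Suppose first that $h$ passes. Take the Schur complement of the block $\mathcal V_j$ in the determinant. By Lemma 3.5, $X(h)$ equals $X^+$ with $\mathcal E_{h,j},\chi_{h,j}$ in place of $\mathcal E_{h^+},\chi_{h^+}$. To fix the sign of the square root, multiply the remaining blocks of $\mathsf U$ by $s$ and compare the two polynomials at $s=0$.

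Thus $X(h)$ is a linear combination of the quantities in Lemma 3.6, with coefficients that do not depend on the variables of $\mathsf X_j$. This gives the constant term. It also proves the following statement for passing $h$:
$$X(h)\text{ is a Laurent polynomial of degree at most }d_p(h)\text{ in each }z_p.\tag{3.9}$$
We extend (3.9) to all $h$. This suffices, because some $d_p(h)$ is negative when $h$ does not pass.

Fix a component $\mathfrak c$, and let $w_1,\dots,w_n$ be the roots of its basis modes in $\mathcal V^+$. The function $X(h)$ is a linear combination of the $\Psi_h(S)$. By Proposition 3.4, $X(h-2k\mathbf 1_{\mathfrak c})$ is therefore a linear combination of the $k$-th powers of the $M=2^n$ numbers
$$\mu_\epsilon=C_{\mathfrak c}\prod_i(1+\epsilon_iw_i),\qquad\epsilon\in\{\pm1\}^n .$$
Write $\prod_\epsilon(s-\mu_\epsilon)=\sum_{k=0}^Me_ks^k$.

The coefficients of $\prod_i(s-w_i^2)$ are polynomials in $z_{\mathfrak c}$ of degree at most $2$. Its value at $s=1$ is a nonzero constant times $z_{\mathfrak c}^2$. The $e_k$ are symmetric polynomials in the $w_i^2$, so they are polynomials in $z_{\mathfrak c}$. Moreover $e_0$ is a nonzero constant times $z_{\mathfrak c}^M$.

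Landau's inequality for the Mahler measure gives $\prod_i\max(1,|w_i|^2)=O(|z_{\mathfrak c}|^2)$ as $z_{\mathfrak c}\to\infty$. So $\mu_\epsilon=O(|z_{\mathfrak c}|)$, and $\deg e_k\le M-k$. In the recurrence
$$X(h)=-\sum_{k=1}^M\frac{e_k}{e_0}\,X(h-2k\mathbf 1_{\mathfrak c}),$$
the coefficient $e_k/e_0$ is thus a Laurent polynomial in $z_{\mathfrak c}$ of degree at most $-k$.

Lowering $h$ by $2k$ on $\mathfrak c$ raises $d_p$ by $k$ for $p\in\mathfrak c$, and leaves the other $d_p$ unchanged. Induction on the total number of lowerings needed to make $h$ pass proves (3.9). ∎

### 3.4. Conclusion of the proof

We show by downward induction on $j$ that (2.7) holds for the process started at stage $j$ from any profile. Let $h'$ be the profile at the end of stage $j$.

By the Markov property, the induction hypothesis and Proposition 3.7, the required probability is the integral over $\Gamma$ of $\mathbb E\,X(h')$ times the scalar factors of the later stages. Expectation and integration may be exchanged, because $X$ grows at most exponentially with the height and the number of drops is dominated by a Poisson variable.

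For an initial profile $h$, Proposition 3.4 gives
$$\mathbb E\,\Psi_{h'}(S)=e^{\tau_j\lambda_j}\mu_j^{-k_j}\prod_Se^{-\tau_jw/2}\zeta(w)^{-k_j}\cdot\Psi_h(S).\tag{3.10}$$
The matrix $\Omega^{-1}$ matches each basis mode with exactly one other. So inserting the product over $S$ into (1.2) amounts to restoring $\mathsf U$ on $\mathcal V_j$. This is (2.7). ∎

## 4. Proofs of limit theorems

### 4.1. Proof of Theorem 2.1

Divide heights by $\sqrt N$, put $y=\sqrt Nw$, and give each lattice point the weight $2/\sqrt N$. The last change multiplies $\chi$ and $\Omega$ by the same constant. All estimates below are uniform in $z\in\Gamma$ and in large $N$.

**Roots.** The numerators of the $\Delta_{\mathfrak c}$, suitably normalized, converge locally uniformly in $y$. So bounded roots converge, and they remain simple for intervals. These numerators are bounded by $Ce^{C|y|^2}$ and are bounded below at $y=0$. By Jensen's formula, there are at most $CR^2$ roots with $|y|\le R$, for $R\ge1$.

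Consider a root with $\operatorname{Re}w>0$ and $|y|$ large. The root equation gives $|1-w^2|=e^{-\delta}$ with $0<\delta\le CN^{-1}\log|y|$. Hence $|w|\le\sqrt2$, and $\delta/|w|^2$ is small.

Write $|1\pm w|^2=e^{-\delta\pm\varsigma}$, so that $|\zeta|=e^{-\varsigma}$. Then
$$1+|w|^2=e^{-\delta}\cosh\varsigma,\qquad2\operatorname{Re}w=e^{-\delta}\sinh\varsigma .$$
The first identity shows that $c|w|\le\varsigma\le C|w|$. The second gives
$$\log|\mathsf U|=\tfrac{\tau_j}4\big(\varsigma-e^{-\delta}\sinh\varsigma\big)+O(1)\le\tfrac{\tau_j}4\big(\delta\varsigma-e^{-\delta}\varsigma^3/6\big)+O(1).$$
Also, $(1-w^2)\partial_y\log\kappa_{\mathfrak c}$ has modulus comparable to $|y|$ at large roots. Thus, at all roots,
$$|\mathsf U|\le Ce^{-c|y|^3},\qquad|\omega|\ge c,\tag{4.1}$$
where $\omega$ is evaluated on a matched pair of basis modes.

Along a convergent sequence of roots, $\omega$ converges. So does $\mathsf U$, to $e^{t_jy^3/6}$, because $-\frac14\log\zeta-\frac w2=\frac{w^3}6+O(w^5)$.

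**Scattering forms.** Fix the windows and the smooth function $\vartheta$. By the estimates above, the truncations and their images under $\tilde{\mathsf C}_j$ are bounded by $\exp(C(1+|y|)(1+|r|))$.

A mode satisfies the free equation exactly. So, for $r$ outside a fixed bounded set, only those walks contribute to $\sigma(r)$ that move by at least $|r|-C$. The Cauchy–Schwarz inequality and Hoeffding's maximal inequality give
$$|\sigma(r)|\le\exp\big(C(1+|y|^2)+C|y||r|-cr^2\big).$$
Since $\|\tilde{\mathsf K}_j\|\le1/2$, we obtain from (2.4)
$$|\chi_j(\Xi,\Xi')|\le\exp\big(C(1+|y|^2+|y'|^2)\big).\tag{4.2}$$

Embed lattice functions in $L^2$ as step functions, with the height $r$ representing $N^{-1/2}(r-2,r]$. The wall kernels are signed measures of bounded variation that converge weakly to $A_u$. Hence $\tilde{\mathsf C}_j$ converges strongly.

Let $\varphi$ be continuous with compact support. Donsker's theorem shows that $\tilde{\mathsf T}_j\varphi(r)$ converges for all $r$ except the countably many atoms of $\max(f-B)$ or $\min(g-B)$. Gaussian domination then gives strong convergence of $\tilde{\mathsf T}_j$. The same argument gives convergence of $\sigma$, with the bound above.

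The resolvents converge strongly by their Neumann series. So each entry of $\chi_j$ converges to (2.4). Antisymmetry passes to the limit, and so does independence of the truncations.

**Energies.** Expand the $n$-th term of (2.2) over itineraries, that is, over the choices of the old or the new geometry at each end. There are at most $C2^n$ itineraries.

For a fixed itinerary a closed path has the form $r+\varpi$, where $\varpi$ starts and ends at $0$ and consists of $n$ walks and at most $n$ wall jumps. The admissible values of $r$ form an interval or a half-line. Its endpoints are maxima or minima of differences between $\varpi$ and the levels, $f$, or $g$. In the half-line case, (2.2) subtracts the corresponding half-line at $0$.

So integration over $r$ gives a functional $Q(\varpi)$ that is Lipschitz in the uniform norm and satisfies $|Q|\le C+2\|\varpi\|_\infty$. These functionals converge as $N\to\infty$.

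Given the jumps, the walks form a single random walk bridge, whose weight is a bounded transition density. The local central limit theorem and the invariance principle for bridges [L] give convergence of each term. The jumps have exponential tails, so $\|\varpi\|_\infty$ is uniformly integrable and has mean at most $Cn$. Therefore
$$\text{the $n$-th term of (2.2), with absolute weights, is at most }C\big(2\max_p|z_p|\big)^n.\tag{4.3}$$
The same bound holds for each fixed $N$. Thus $\mathcal E_j$ converges and is bounded.

**Conclusion.** Since $\log\mu_j=O(N^{-1/2})$,
$$\tau_j\lambda_j-k_j\log\mu_j=\frac{\tau_j}{8\pi}\int_{\mathbb R}\frac{s^2}{1+s^2}\log\Delta_j(\mathrm is)\,ds+o(1).$$
After the substitution $s\mapsto s/\sqrt N$, this converges by dominated convergence to the exponent in (2.5).

In (1.2), only unions of matched pairs contribute. By (4.1), (4.2) and Hadamard's inequality, a union of $k$ pairs contributes at most
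$$(2k)^{k/2}\prod Ce^{C|y|^2-c|y|^3},$$
where the product runs over the pairs.

By the count of roots, the sum of $Ce^{C|y|^2-c|y|^3}$ over all roots is bounded, with uniformly small tails. So the terms with $k$ pairs sum to at most $(2k)^{k/2}C^k/k!$. This is summable in $k$, and we may pass to the limit in (2.7) term by term. ∎

### 4.2. Proof of Theorem 2.2

Couple all initial profiles by using the same Poisson clock at each site. The dynamics and the changes of gluing then preserve order and commute with shifts by even constants. In particular, they do not increase uniform distances.

**Tightness.** We show that $N^{-1/2}\max|h|$ is tight at the end of every stage. By the coupling, it suffices to treat one stage and one component, started from the profile with values $0$ and $1$.

For the scatterer $(\mathsf T_h,\mathsf C)$ we have $Q(\varpi)=-\max(N^{-1/2}h-\varpi)+o(1)$. So, uniformly in $h$,
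$$\log\mathcal E_h=-s_N\,N^{-1/2}\max h+O(1),\qquad s_N=\tfrac12\sqrt N\log\mu_{\mathfrak c}\to\frac1{4\pi}\int_{\mathbb R}\log\Delta_{\mathfrak c}(\mathrm is)\,ds .$$
Take $z_{\mathfrak c}^2$ real for an interval, and $z_{\mathfrak c}$ real for a circle. Then $\mathcal E_h>0$, and the limit of $s_N$ can be given either sign. By (3.10) with $S=\emptyset$, the expectation of $\mathcal E_{h'}$ is bounded. Hence $N^{-1/2}\max h'$ is tight.

To control the oscillation, compare with the process whose increments are stationary. On a circle the stationary law is the uniform law on bridges.

On an interval with $n$ edges we use [BZ, Theorem 1.1]. It states that the stationary increments are those of the first of two independent simple random walks, reweighted by
$$\theta_u^{-\min Z}\,\theta_v^{\,Z_n-\min Z}.$$
Here $Z$ is half the difference of the walks, and $\theta_u,\theta_v$ are the values of $\theta$ at the two walls. This is the lattice form of the weight in [BK]. The weight is at most $1$, and by Donsker's theorem its mean is bounded below.

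In both cases the stationary oscillation, divided by $\sqrt N$, is tight. The coupling transfers this to $h'$.

**Identification of the limit.** Fix $\delta>0$ and even integers $\delta_N$ with $\delta_N/\sqrt N\to\delta$. Consider the process in which each $H_J$ is rounded up to a multiple of $\delta_N$ before the next stage starts. Under the coupling, its heights lie between those of the original process and those heights plus $m\delta_N$.

Let $g_N$ be the largest profile that is at most $\sqrt Ns_i$ at each $x_i$. As in (1.1), the probability that the rounded junction heights equal $r$ and that the final profile is at most $g_N$ is
$$\Big(\prod_J\nabla_J^{\delta_N}\Big)\Phi_N(r,r,g_N).$$
By Theorem 2.1 and tightness, the sums of these probabilities converge to the sum $\Sigma_\delta(\bar r,s)$ that appears in (2.6).

Let $G$ be the distribution function of any subsequential limit of the vector in the theorem. The coupling gives
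$$G\big(\bar r-(m+2)\delta,\ s-(m+2)\delta\big)\le\Sigma_\delta(\bar r,s)\le G(\bar r+\delta,\ s+\delta).$$
Letting $\delta\downarrow0$ identifies $G$ at its continuity points. So all subsequential limits agree, and (2.6) holds. ∎

## References

[ACS] A. Aggarwal, I. Corwin, D. Schmid. Periodic directed landscape. arXiv:2607.18104.

[BCY] G. Barraquand, I. Corwin, Z. Yang. Stationary measures for integrable polymers on a strip. *Invent. Math.* 237 (2024).

[BK] W. Bryc, A. Kuznetsov. Markov limits of steady states of the KPZ equation on an interval. *ALEA* 19 (2022).

[BL] J. Baik, Z. Liu. Multipoint distribution of periodic TASEP. *J. Amer. Math. Soc.* 32 (2019).

[BLD] G. Barraquand, P. Le Doussal. Steady state of the KPZ equation on an interval and Liouville quantum mechanics. *Europhys. Lett.* 137 (2022).

[BLL] J. Baik, Y. Liao, Z. Liu. Periodic KPZ fixed point with general initial conditions. arXiv:2603.01964.

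[BO] A. Borodin, A. Okounkov. A Fredholm determinant formula for Toeplitz determinants. *Integral Equations Operator Theory* 37 (2000).

[BZ] W. Bryc, P. Zatitskii. A two-line representation of stationary measure for open TASEP. arXiv:2403.03275.

[CK] I. Corwin, A. Knizel. Stationary measure for the open KPZ equation. *Comm. Pure Appl. Math.* 77 (2024).

[CN] N. Crampé, R. I. Nepomechie. Equivalent T-Q relations and exact results for the open TASEP. arXiv:1806.07748.

[DZ] D. Dauvergne, L. Zhang. The directed landscape in half-space. arXiv:2604.10020.

[GP] U. Godreau, S. Prolhac. Riemann surface crossover for the spectral gaps of open TASEP. arXiv:2104.03143.

[L] T. M. Liggett. An invariance principle for conditioned sums of independent random variables. *J. Math. Mech.* 18 (1968).

[LL] G. F. Lawler, V. Limic. *Random Walk: A Modern Introduction.* Cambridge University Press, 2010.

[MQR] K. Matetski, J. Quastel, D. Remenik. The KPZ fixed point. *Acta Math.* 227 (2021).

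[NQR] M. Nica, J. Quastel, D. Remenik. Solution of the Kolmogorov equation for TASEP. *Ann. Probab.* 48 (2020).

[P] S. Prolhac. Finite-time fluctuations for the totally asymmetric exclusion process. *Phys. Rev. Lett.* 116 (2016).

[S] J. R. Stembridge. Nonintersecting paths, Pfaffians, and plane partitions. *Adv. Math.* 83 (1990).

[Z] X. Zhang. TASEP in half-space. arXiv:2409.09974.
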